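\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\MD}{{\mathcal M}_{\mathrm{Dol}}}
\newcommand{\MB}{{\mathcal M}_{\mathrm{B}}}
\newcommand{\ptau}{{}^{\mathfrak p}\tau}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
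\newtheorem{remark}{Remark}

\title{$P=W$ for every fiber of the Hitchin map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each point of the Hitchin base of a moduli space of parabolic Higgs bundles with generic weights, in any rank and genus, we attach a smooth affine variety of Stokes data on the spectral curve. We show that it is homotopy equivalent to the Hitchin fiber, and that the equivalence matches the perverse filtration with the weight filtration. The spectral curve may be singular, reducible and non-reduced. We also prove $P=W$ over every semialgebraic open subset of the base.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

This paper concerns the moduli space $\MD$ of parabolic Higgs bundles of rank $n$ on a compact Riemann surface $X$ with punctures $D$, and the homeomorphism $\psi\colon\MD\to\MB$ onto the associated character variety. The rank, the genus and the number of punctures are arbitrary. The local monodromies lie in generic unitary conjugacy classes, so that both spaces are smooth, of the same dimension $2d$. Higgs bundles of coprime rank and degree on a closed surface are a special case.

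The $P=W$ conjecture compares two filtrations on the cohomology of the whole moduli space. The perverse filtration $P$, however, is local on the base of the Hitchin map $h\colon\MD\to\B$. Our aim is to show that the weight filtration $W$, and the equality of the two, are local as well.

In Section~\ref{sec:stokes} we attach to each $a\in\B$ an explicit smooth affine variety $\MB(a)$. Its points are local systems on the reduced spectral curve of $a$, of rank equal to the multiplicity, together with Stokes data at the punctures and at the points where eigenvalues collide. We have $\MB(0)=\MB$. Cohomology has rational coefficients throughout.

\begin{theorem}\label{thm:fiber}
For every $a\in\B$, the large scale limit of $\psi$ along the ray through $a$ gives a homotopy equivalence
$$\psi_a\colon h^{-1}(a)\to\MB(a),$$
and for all $j,k$ we have
$$P_kH^j(h^{-1}(a))=\psi_a^*W_{2k}H^j(\MB(a))=\psi_a^*W_{2k+1}H^j(\MB(a)).$$
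The map $H^*(\MB)\to H^*(\MB(a))$ given by restriction to the fiber is a morphism of mixed Hodge structures.
\end{theorem}

\begin{theorem}\label{thm:open}
For every semialgebraic open set $U\subset\B$, the space $H^*(h^{-1}(U))$ carries a mixed Hodge structure. It is compatible with cup products and with restriction to smaller open sets and to fibers, and for $U=\B$ it is the one of $\MB$. For all $j,k$ we have
$$P_kH^j(h^{-1}(U))=W_{2k}H^j(h^{-1}(U))=W_{2k+1}H^j(h^{-1}(U)).$$
\end{theorem}

Since $W$ is multiplicative and $P$ satisfies the relative hard Lefschetz theorem~\cite{BBD}, we obtain at once:

\begin{cor}
On every Hitchin fiber we have $P_k\cup P_l\subset P_{k+l}$. For every $a$ and $k\geq 0$, the $k$-th power of an ample class of $\MD$ induces isomorphisms
$$\Gr^W_{2d-2k}H^j(\MB(a))\cong\Gr^W_{2d+2k}H^{j+2k}(\MB(a)).$$
\end{cor}

Our starting point is the work of Sz.~Szab\'o~\cite{Sz} on rank $2$ over the $5$-punctured sphere, with monodromy eigenvalues $\pm\sqrt{-1}$. His theorem identifies $H^j(\MD)/P_{j-1}$ with $\Gr^W_{2j}H^j(\MB)$. It is the case $U=\B$, $k=j-1$ of Theorem~\ref{thm:open} for that moduli space. His proof compares one smooth Hitchin fiber with a torus at infinity in $\MB$, and Theorem~\ref{thm:fiber} extends this comparison to all fibers.

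We now describe the other work on which we build. The $P=W$ conjecture is due to M.~de~Cataldo, T.~Hausel and L.~Migliorini~\cite{dCHM}. For closed surfaces it was proved by D.~Maulik and J.~Shen~\cite{MS}, and by T.~Hausel, A.~Mellit, A.~Minets and O.~Schiffmann~\cite{HMMS}, who also treat parabolic bundles. A third proof, by D.~Maulik, J.~Shen and Q.~Yin~\cite{MSY}, gives multiplicativity of $P$ for integral spectral curves. T.~Su~\cite{Su} has recently proved the conjecture for generic character varieties of all reductive groups. So the cases $a=0$ and $U=\B$ of our theorems are known, although we do not use this.

The Geometric $P=W$ conjecture of L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson~\cite{KNPS} was proved, in a corrected form, by P.~Huang and T.~Su~\cite{HS}. By M.~Mauri, E.~Mazzon and M.~Stevenson~\cite{MMS}, it governs the top weight. Theorem~\ref{thm:open} for $U=\B\setminus\{0\}$ describes all weights near infinity.

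A local form of $P=W$ has been expected. Z.~Dancso, M.~McBreen and V.~Shende~\cite{DMS} proved one for hypertoric models of the neighbourhoods of nodal fibers. Their Betti spaces are moduli of microlocal sheaves in the sense of R.~Bezrukavnikov and M.~Kapranov~\cite{BK}. The relation between plane curve singularities and the Stokes data of their links was studied by V.~Shende, D.~Treumann and E.~Zaslow~\cite{STZ}. For affine Springer fibers, statements like Theorem~\ref{thm:fiber} were proposed by M.-T.~Trinh~\cite{Tr} and, in the homogeneous case, by R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun~\cite{BBMY}. Our definition of $\MB(a)$ follows these ideas. As far as we know, the two theorems are new for general $a$ and $U$.

The proof has three parts. First, rescaled harmonic metrics converge to norms on a local system over a valued field, and such norms have a reduction in $\MB(a)$. This uses the viewpoint of~\cite{KNPS} and estimates of C.~Simpson~\cite{Sim} and T.~Mochizuki~\cite{Moc}; see also~\cite{SS}. Second, we invert the reduction by Newton's method. This step takes the place of the non-abelianization of~\cite{GMN} and of sheaf quantization~\cite{Kuw}. Third, a torus action on $\MB(a)$ bounds its weights exactly as the support condition bounds the stalks of a perverse sheaf. Together with duality, this forces $P=W$. We do not treat torsion coefficients, other structure groups or non-generic classes.

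\section{Basic notions and preparatory results}

\subsection{Moduli spaces and the Hitchin map}

Let $X$ be connected of genus $g_X$, and let $D\subset X$ be finite and non-empty. For $p\in D$ fix the conjugacy class $\cC_p\subset\Gl_n(\C)$ of a unitary matrix, and put $\cC_p=\{1\}$ for $p\notin D$. We assume that the classes are \emph{generic}: $\prod_p\det\cC_p=1$, and for $0<m<n$ one cannot choose $m$ eigenvalues of each $\cC_p$ with total product $1$. All local systems on $X\setminus D$ with these local monodromies are then irreducible. Their moduli space $\MB$, which we assume non-empty, is smooth and affine~\cite{HLRV}, of dimension
\begin{equation}\label{eq:dim}
2d=n^2(2g_X-2)+2+\sum_p\dim\cC_p.
\end{equation}

Let $\MD$ be the moduli space of stable strongly parabolic Higgs bundles of parabolic degree $0$ with the corresponding weights. Each of them has a harmonic metric, with Chern connection $\nabla^{\mathrm{Ch}}$, such that $\nabla=\nabla^{\mathrm{Ch}}+\theta+\theta^\dagger$ is flat. Taking monodromy gives the homeomorphism $\psi$ \cite{Sim,BB}, by which we identify the two spaces. The characteristic polynomial of $\theta$ defines the proper map~\cite{Yok}
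$$h\colon\MD\to\B=\bigoplus_{i=1}^nH^0\big(X,K_X^i((i-1)D)\big).$$
It need not be surjective. Scaling of $\theta$ gives actions $x\mapsto R\cdot x$ and $a\mapsto R\cdot a$ of $\R_{>0}$, for which $h$ is equivariant.

For a point or an open set $U\subset\B$, the \emph{perverse filtration} is
$$P_kH^j(h^{-1}(U))=\im\big(H^j(U,\ptau_{\leq k+d}\mathbf Rh_*\Q)\to H^j(h^{-1}(U))\big),$$
the truncation being taken on $\B$.

\subsection{Spectral curve}

Fix $a\in\B$. Let $\pi\colon\Sigma\to X$ be the normalization of the reduced spectral curve, and let $r$ be the locally constant function on $\Sigma$ recording the multiplicities. Near $p\in D$ the roots of $a$ are $O(|z|^{1/n-1})\,dz$, so the tautological $1$-form $\lambda$ is holomorphic on $\Sigma$. Let $g(a)$ be the sum of the genera of the components of $\Sigma$. The following Severi inequality is well known.

\begin{prop}\label{prop:severi}
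Every irreducible subvariety $Z\subset\B$ has a dense open subset on which $g(a)\geq\dim Z$.
\end{prop}

\begin{proof}
After shrinking $Z$, the curves $\Sigma$ form a smooth family with constant multiplicities and constant ramification over $D$. Given a tangent vector of $Z$, differentiate $\lambda$ while keeping the point of $X$ fixed. Away from $D$, the result $\dot\lambda$ is the contraction of the symplectic form of $T^*X$ with the variation of the map $\Sigma\to T^*X$, so it is holomorphic. Over $D$ we can write $z=w^m$ and $\lambda=\ell(w)\,dw$ with $m$ constant and $\ell$ holomorphic, so $\dot\lambda$ is holomorphic there too. If $\dot\lambda=0$ then $\dot a=0$. Hence $T_aZ$ embeds in $H^0(\Sigma,K_\Sigma)$.
\end{proof}

Let $S$ consist of $D$ and the finitely many points where distinct roots of $a$ meet. Let $\widehat X$ be the real oriented blow-up of $X$ at $S$, with boundary circles $\partial_p$. The covering $\pi$ of $X\setminus S$ extends to a covering $\widehat\Sigma\to\widehat X$. A \emph{chart} is a small disc in $X\setminus S$, or a small sector at some $p\in S$ together with its arc of $\partial_p$. On a chart we label the sheets by indices $i$, with multiplicities $r_i$, and choose harmonic functions $\varphi_i$ with
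$$d\varphi_i=-2\Re\lambda_i.$$
On a sector we always require $\varphi_i(p)=0$.

\subsection{Large scale limits}\label{ssec:limits}

A \emph{family} is a collection of objects indexed by a set with an ultrafilter, together with a function $R$ on this set tending to $\infty$. Limits are taken along the ultrafilter. For a family of complex numbers put $|z|_K=\lim|z|^{1/R}$. We call $z$
$$\text{\emph{moderate} if }|z|_K<\infty,\qquad\text{\emph{mild} if }|z|_K\leq1,\qquad\text{\emph{negligible} if }|z|_K<1.$$
We use the same words for vectors and for points of affine varieties. Moderate numbers modulo those with $|z|_K=0$ form Robinson's field $K$. It is algebraically closed, and $|\cdot|_K$ is a non-archimedean absolute value, trivial on $\C$. We write $\cO$ for its valuation ring, $\Bbbk$ for its residue field, $\bar z$ for the residue of $z$, and $\e^c\in K$ for the class of $e^{cR}$. We drop the subscript $K$ when no confusion can arise.

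We return from families to uniform statements by the following principle: a set that belongs to every ultrafilter containing a filter $\mathfrak f$ belongs to $\mathfrak f$.

We need two consequences of the \L ojasiewicz inequalities~\cite[Section~2.6]{BCR}. Let $Y\subset\C^N$ be a closed smooth subvariety. A mild family in $\C^N$ with residue in $Y(\Bbbk)$ is at negligible distance from $Y$, and lies in the open set where the nearest point retraction onto $Y$ is defined and continuous. Next, let $Y$ be the quotient of a closed invariant subvariety of a representation of a reductive group. The vectors of minimal norm in their orbits, modulo a maximal compact subgroup, map homeomorphically onto $Y$~\cite{Sch}. Their norm has polynomial growth on $Y$, so minimal representatives of a mild family are mild.

\subsection{Mixed Hodge structures at infinity}\label{ssec:mhs}

Let $Y$ be a smooth affine variety. On $Y^+=Y\times\C^\times$, with last co-ordinate $t$, put $R=-\log|t|$. For a filter $\mathfrak f$ on $Y^+$, let $H^*(\mathfrak f)$ be the direct limit of the cohomology of its members. We call $\mathfrak f$ \emph{moderate} if, along $\mathfrak f$, we have $R\to\infty$ and $|f|^{1/R}$ is bounded for each $f\in\C[Y]$.

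For a compactification $\jmath\colon Y^+\to\overline Y$, let $Z\subset\overline Y$ be the Zariski closure of the set of cluster points of $\mathfrak f$. The intersections of $Y^+$ with neighbourhoods of $Z$, for all $\overline Y$, generate a filter $\widehat{\mathfrak f}\subset\mathfrak f$, the \emph{hull} of $\mathfrak f$. We have
$$H^*(\widehat{\mathfrak f})=\varinjlim_{\overline Y}H^*(Z,\mathbf R\jmath_*\Q).$$
By M.~Saito's theory~\cite{Sai,DS}, the groups on the right carry mixed Hodge structures, and so do the relative groups for closed subvarieties $Z'\subset Z$. Pull-backs, cup products and connecting homomorphisms respect them. Thus $H^*(\widehat{\mathfrak f})$ and its relative versions are direct limits of mixed Hodge structures with the same functoriality.

A moderate ultrafilter $\omega$ on $Y^+$ is a family, so it defines a field $K_\omega$ and a point of $Y(K_\omega)$.

\begin{prop}\label{prop:hull}
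Let $\mathfrak f$ be moderate and let $\omega\supset\widehat{\mathfrak f}$ be an ultrafilter. Then $\omega$ is moderate. There are an ultrafilter $\omega'\supset\mathfrak f$ and an algebraically closed valued extension of both $K_\omega$ and $K_{\omega'}$ over which the two points of $Y$ coincide.
\end{prop}

\begin{proof}
Any finite set of regular functions on $Y^+$ extends to morphisms $\overline Y\to\C P^1$ for some $\overline Y$, and $\omega$ converges to a point of $Z$. So a regular function tending to $0$ along $\mathfrak f$ does so along $\omega$. Applying this to $t$ and to $ft^k$, with $k$ large, we see that $\omega$ is moderate. Put $v(f)=\lim_\omega|f|^{1/R}$.

Take finitely many valid inequalities $v(f)<e^{k/m}$ or $v(f)>e^{k/m}$. They imply that certain functions $u_l=(f^mt^k)^{\pm1}$ tend to $0$ along $\omega$. Hence $Z\not\subset\bigcup_l\{u_l=\infty\}$, and all $u_l$ are finite at some cluster point of $\mathfrak f$. So some ultrafilter containing $\mathfrak f$ satisfies the corresponding non-strict inequalities. By compactness of the space of ultrafilters, some $\omega'\supset\mathfrak f$ has seminorm $v$. Now $K_\omega$ and $K_{\omega'}$ are valued extensions of the fraction field of $\C[Y]/\ker v$, and two such extensions embed in a common one.
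\end{proof}

\section{Stokes data on the spectral curve}\label{sec:stokes}

The definitions and Propositions~\ref{prop:normal} and~\ref{prop:simple} below apply over any algebraically closed field containing $\C$.

\subsection{Stokes structures}

For $\vartheta\in\partial_p$ write $j\leq_\vartheta i$ if $\varphi_j\leq\varphi_i$ on a sector around $\vartheta$. This order is total for all but finitely many $\vartheta$. A \emph{Stokes structure} on a local system $W$ on $\partial_p$ is a system of subspaces $W_{\leq i,\vartheta}$ which is locally of the form $\bigoplus_{j\leq_\vartheta i}W_j$, for a flat grading $W=\bigoplus W_i$. Morphisms are flat maps preserving these subspaces. The graded pieces form a local system $\gr W$ on $\pi^{-1}(\partial_p)$.

For $i\neq j$, the function $\varphi_j-\varphi_i$ is the real part of a Puiseux series, with leading term $cz^{\alpha_{ij}}$ and $\alpha_{ij}>0$. We call $(\vartheta,i,j)$ an \emph{arrow} if this term is real and negative in the direction $\vartheta$.

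\begin{prop}\label{prop:normal}
Let $L$ be a local system on $\pi^{-1}(\partial_p)$, and let $\mathbb U_p$ be the product of the spaces $\Hom(L_i,L_j)_\vartheta$ over all arrows. Given $(N_{\vartheta,i,j})\in\mathbb U_p$, cut $\pi_*L$ at each $\vartheta$ and reglue it by $1+\sum_{i,j}N_{\vartheta,i,j}$. This is a bijection from $\mathbb U_p$ to the isomorphism classes of Stokes structures $W$ with an identification $\gr W\cong L$. If $W$ is presented by graded frames on a fixed cover, its normal form depends polynomially on the transition matrices and their inverses.
\end{prop}

\begin{proof}
Suppose first that all $\alpha_{ij}$ are equal to $\alpha$. The functions $\Re(cz^\alpha)$ and $\Re(\bar cz^{-\alpha})$ have the same sign. So the orders are those of an irregular connection with one level, and the bijection is the classical description by Stokes matrices; see~\cite{Boa}.

In general let $\alpha$ be the least exponent, and call $i,j$ equivalent if $i=j$ or $\alpha_{ij}>\alpha$. The order is lexicographic with respect to these classes. Hence a Stokes structure amounts to a one-level structure indexed by the classes, together with Stokes structures on its graded pieces, which live on covering circles. The bijection follows by induction on the number of sheets.

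For the last claim, refine the presentation so that its gluing points include the directions of all arrows. Every presentation then arises from a unique normal form by unique unipotent changes of frame on the arcs. This is a bijective morphism of smooth varieties, hence an isomorphism.
\end{proof}

\begin{defn}
A \emph{Stokes datum of type $a$} consists of a local system $L$ of rank $r$ on $\widehat\Sigma$ and, for each $p\in S$, a Stokes structure $W_p$ with monodromy in $\cC_p$ and an identification $\gr W_p\cong L|_{\pi^{-1}(\partial_p)}$.
\end{defn}

In the next statement we allow $S$ to be enlarged, and $L$ to have any ranks, possibly zero, as long as $\pi_*L$ has rank $n$.

\begin{prop}\label{prop:simple}
A non-zero morphism $g$ of Stokes data is an isomorphism. In particular, all endomorphisms are scalar.
\end{prop}

\begin{proof}
We first show that $g_p\colon W_p\to W'_p$ and $\gr g_p$ have the same rank. Let $m>0$ be the rank of $g_p$. In graded frames, an $m\times m$ minor has columns on sheets $i_1,\dots,i_m$ and rows on sheets $j_1,\dots,j_m$. Let $\phi$ be the maximum of $\sum_l(\varphi_{j_l}-\varphi_{i_l})$ over the non-zero minors. Changes of grading are triangular, so $\phi$ is well defined on a punctured disc about $p$. It is subharmonic, non-positive, and tends to $0$ at $p$. Hence $\phi=0$, and the sum vanishes identically for some non-zero minor. As $g_p$ is triangular, only its diagonal blocks contribute to that minor. So $\gr g_p$ has rank $m$.

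Now let $m>0$ be the rank of $g$ on $\pi_*L$. Locally on $\partial_p$, choose homogeneous flat sections $e_1,\dots,e_m$ with independent images under $\gr g_p$. The rule $\bigwedge g_pe_l\mapsto\bigwedge(\gr g_p)e_l$ is a flat isomorphism $\det\im g_p\cong\det\im\gr g_p$. It does not depend on the choices, because where the order is total it is the canonical isomorphism. So the monodromy along $\partial_p$ of the rank one local system $\det\im(g|_{\pi_*L})$ is a product of $m$ eigenvalues of $\cC_p$. These monodromies have product $1$, and genericity gives $m=n$.
\end{proof}

\subsection{The variety $\MB(a)$}

Choose a non-empty finite subset of each $\partial_p$ containing the directions of the arrows, and frame $L$ at all points above these subsets. Framed local systems form a product of general linear groups. Let $\widetilde\cR$ be its product with all $\mathbb U_p$, and let $\cR\subset\widetilde\cR$ be the closed subvariety where the monodromy $m_p$ of each $W_p$ lies in $\cC_p$. The group $G$ of changes of frames is reductive, and $G/\C^\times$ acts freely on $\cR$ by Proposition~\ref{prop:simple}. By Luna's slice theorem, $\cR$ is a principal bundle over the affine variety
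$$\MB(a)=\cR/G,$$
whose points are the isomorphism classes of Stokes data of type $a$.

The torus $T=H^1(\Sigma,\pi^{-1}(S);\C^\times)$ acts on $\MB(a)$. It multiplies the transport of $L$ along paths between boundary circles by scalars, and leaves the $W_p$ unchanged.

\begin{prop}\label{prop:variety}
Suppose that $\MB(a)$ is non-empty. Then it is smooth of pure dimension $2d$, and $g(a)\leq d$. Every weight $w$ of $H^j(\MB(a))$ satisfies
\begin{equation}\label{eq:level}
j-\frac w2\leq d-g(a).
\end{equation}
\end{prop}

\begin{proof}
On $\widetilde\cR$ we have $\prod\det m_p=1$. We claim that, inside this hypersurface, $(m_p)$ is transverse to $\prod\cC_p$. A conormal vector of $\prod\cC_p$ has the form $\sum\tr(\beta_p\dot m_pm_p^{-1})$, with $\beta_p$ a flat endomorphism of $W_p$. Suppose that it vanishes on the tangent space of $\widetilde\cR$.

Reglue $W_p$ at one direction by $1+\epsilon N$, where $N$ strictly lowers the filtration. By Proposition~\ref{prop:normal} this gives a curve in $\widetilde\cR$, so $\tr(\beta_pN)=0$. Hence $\beta_p$ preserves the Stokes structure. Next, reglue $L$ along an arc between two boundary points by $1+\epsilon N$, with $N$ flat along the arc, and reglue the $W_p$ at its ends by filtered lifts. We find that $\tr(N\gr\beta)$ takes the same value at both ends. So the $\gr\beta_p$ extend to a flat endomorphism of $L$. By Proposition~\ref{prop:simple} all $\beta_p$ are the same scalar, which proves the claim and smoothness.

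Counting arrows gives $\dim\mathbb U_p=\sum_{i\neq j}r_ir_j\alpha_{ij}$. The pluricanonical form $\prod_{i\neq j}(\lambda_i-\lambda_j)^{r_ir_j}$ has order $\sum_{i\ne j} r_ir_j(\alpha_{ij}-1)$ at $p\in S$ and no other zeros or poles. Hence $\sum_p\dim\mathbb U_p=-\chi(\widehat X)\sum_{i\neq j}r_ir_j$. Adding the contribution $-\chi(\widehat X)\sum r_i^2$ of $L$, we get $\dim\widetilde\cR-\dim G=-n^2\chi(\widehat X)$. Therefore
$$\dim\MB(a)=-n^2\chi(\widehat X)+2-\sum_{p\in S}(n^2-\dim\cC_p),$$
which is $2d$ by~\eqref{eq:dim}.

Choose loops in $\widehat\Sigma$ forming a basis of $H_1(\Sigma,\Z)$, and a subtorus $T'\cong(\C^\times)^{2g(a)}$ of $T$ on which the values on these loops are co-ordinates. The determinants of the monodromies of $L$ along the loops define $u\colon\MB(a)\to T'$, which is equivariant for an isogeny of $T'$. With $Y=u^{-1}(1)$, the action map $T'\times Y\to\MB(a)$ is therefore a finite \'etale cover. So $Y$ is smooth and affine of dimension $2d-2g(a)$, and $H^j(\MB(a))$ embeds in $\bigoplus_lH^{j-l}(T')\otimes H^l(Y)$. The $l$-th term has weights at least $2(j-l)+l$, and it vanishes unless $l\leq2d-2g(a)$. This gives~\eqref{eq:level}.
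\end{proof}

\begin{remark}
In the setting of~\cite{Sz}, a general spectral curve has genus $2$ and $\MB(a)\cong(\C^\times)^4$. When the sixth branch point falls on a puncture, there are two arrows at that puncture, and
$$\MB(a)\cong(\C^\times)^2\times\{(x,y,\mu):\mu^2(1+xy)=-1\}.$$
\end{remark}

\section{Large scale behaviour of solutions of Hitchin's equations}

\subsection{Normed local systems and their reduction}

Let $K\supset\C$ be any algebraically closed non-archimedean valued field, with absolute value trivial on $\C$, and with a homomorphism $c\mapsto\e^c$ from $\R$ to $K^\times$ such that $|\e^c|=e^c$.

\begin{defn}
Let $V$ be a $K$-local system on $\widehat X$ with boundary monodromies in $\cC_p(K)$, with a norm on each fiber. A flat frame $(e_{i\mu})_{1\leq\mu\leq r_i}$ on a chart is \emph{adapted} at $y$ if
\begin{equation}\label{eq:adapted}
\Big\|\sum z_{i\mu}e_{i\mu}\Big\|_y=\max|z_{i\mu}|\,e^{\varphi_i(y)}.
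\end{equation}
The norm is \emph{of type $a$} if $\widehat X$ is covered by charts having frames adapted at all their points.
\end{defn}

In adapted frames, a flat homomorphism $g$ with blocks $g_{ji}$ satisfies
\begin{equation}\label{eq:opnorm}
\log\|g\|_y=\max_{i,j}\big(\log|g_{ji}|+\varphi_j(y)-\varphi_i(y)\big).
\end{equation}
Suppose that $\|g\|\leq1$ on a chart. By the maximum principle, the terms with $i\neq j$ are negative off the boundary of $\widehat X$. On a sector, $g$ has entries in $\cO$, and $\bar g_{ji}=0$ unless $j\leq_\vartheta i$.

Apply this to the transition matrices, after matching the primitives by means of the factors $\e^c$. The residues of their diagonal blocks define a local system $L$ on $\widehat\Sigma$. On the boundary, the residues of the full matrices define Stokes structures $W_p$. The monodromy of $W_p$ lies in $\cC_p(\Bbbk)$, since it has the right characteristic polynomial and is killed by the minimal polynomial of $\cC_p$. We obtain the \emph{reduction}
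$$\red V\in\MB(a)(\Bbbk).$$
An isomorphism of reductions lifts to flat isometries on small charts: lift its matrix entries, lifting $0$ to $0$. Two such lifts differ by a homomorphism of norm less than $1$.

Let $\Theta_\e\in T(K)$ take the value $\e^{-2\Re\int_\gamma\lambda}$ on a path $\gamma$. Replacing $\e$ by $\e'$ multiplies $\red V$ by the residue of $\Theta_\e\Theta_{\e'}^{-1}$. Hence the set
\begin{equation}\label{eq:class}
\{\eta\in\MB(a)(K):\ \Theta_\e^{-1}\eta\text{ is an $\cO$-point with residue }\red V\}
\end{equation}
does not depend on $\e$.

\begin{prop}\label{prop:unique}
Let $V,V'$ have norms of types $a,a'$. Let $g_\alpha\colon V\to V'$ be flat homomorphisms on the members of a finite cover by charts. Assume that $\sup\|g_\alpha\|=1$, and that $\|g_\alpha-g_\beta\|\leq e^{-\kappa}$ on overlaps, for some $\kappa>0$. Then $a=a'$, and the $g_\alpha$ induce an isomorphism of the reductions. In particular, the type and the reduction depend only on the underlying local system.
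\end{prop}

\begin{proof}
Regard both reductions as Stokes data on the union of the two spectral curves, enlarging $S$ accordingly. By~\eqref{eq:opnorm}, the function $\max(\log\|g_\alpha\|,-\kappa)$ is well defined, bounded and subharmonic on $X\setminus S$. It is therefore constant, equal to $0$. So the $g_\alpha$ induce a non-zero morphism, which is an isomorphism by Proposition~\ref{prop:simple}. The ranks of the two local systems $L$ thus agree on each component, that is, $a=a'$. We may then repeat the argument with the original $S$.
\end{proof}

\begin{prop}\label{prop:glue}
Let a $K$-vector space carry norms indexed by the points of a chart, and let $Y_t$, $t\in[0,1]$, be non-empty compact subsets of the chart. Assume that for $i\neq j$ the function $m_{ij}(t)=\min_{Y_t}(\varphi_i-\varphi_j)$ is strictly monotone. Assume also that each point of $[0,1]$ has a neighbourhood $J$ such that some frame is adapted on $\bigcup_{t\in J}Y_t$. Then some frame is adapted on $\bigcup_{t\in[0,1]}Y_t$.
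\end{prop}

\begin{proof}
It suffices to glue a frame $e$ for $[0,t'']$ with a frame $e'=eg$ for $[t',t''']$, where $t'<t<t''<t'''$. Give matrices the norm $\max|g_{ji}|e^{-m_{ij}(t)}$. It is submultiplicative because $m_{ij}+m_{jk}\leq m_{ik}$. By strict monotonicity, the off-diagonal part of $g$ has norm less than $1$. Its diagonal blocks therefore lie in $\Gl_{r_i}(\cO)$.

Let $\mathrm{pr}$ be the projection to the blocks $(j,i)$ for which $m_{ij}$ increases. The map $N\mapsto\mathrm{pr}(gN)$ is an isometry of the image of $\mathrm{pr}$, hence bijective. So this image contains an $N$ of norm less than $1$ with $\mathrm{pr}(g(1+N))=0$. Then $1+N$ is an isometry on $Y_s$ for $s\geq t$, and $g(1+N)$ is one for $s\leq t$. The frame $e'(1+N)=eg(1+N)$ is adapted on both parts.
\end{proof}

\subsection{Limits of harmonic metrics}

We return to the fields $K$ of Section~\ref{ssec:limits}.

\begin{prop}\label{prop:limit}
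Given $a$, there is a finite cover of $\widehat X$ by charts, and for each $x\in\MB$ and each large $R$ a choice of flat frames on them, with the following property. For every family $x$ with $R^{-1}\cdot h(x)\to a$, the harmonic metrics define a norm of type $a$ on a $K$-local system $V_x$ representing $x$, and the chosen frames are adapted.
\end{prop}

\begin{proof}
\emph{Step 1: the limit norm.} We use Simpson's main estimate~\cite[Proposition~2.1]{Moc}: if a harmonic bundle on the unit disc has Higgs field $f\,dz$ with eigenvalues bounded by $M$, then $|f|\leq C_n(M+1)$ on the disc of radius $\frac12$. It gives $|\theta|\leq CR$ away from $D$. Applied to discs of radius $|z|/2$ near $p\in D$, it gives $|f|\leq C(R|z|^{1/n-1}+|z|^{-1})$. So, between points $y,y'$ of a chart at distance at least $1/R$ from $S$, parallel transport has norm at most
\begin{equation}\label{eq:equi}
\exp\big(CR\dist(y,y')^{1/n}+C\log R\big).
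\end{equation}
Hence the flat sections of moderate norm define a $K$-local system $V_x$, and the norms $\|s\|_y=\lim|s(y)|^{1/R}$ extend continuously to $\widehat X$.

\emph{Step 2: discs in $X\setminus S$.} We follow~\cite[Section~2]{Moc}, allowing multiplicities. Write $\theta=f\,dz$ and $\lambda_i=\ell_i\,dz$. Let $\Pi_i$ be the spectral projector of $f/R$ for the eigenvalues near $\ell_i$. Let $g$ be either $\Pi_i$ or $(f/R-\ell_i)\Pi_i$. It is holomorphic, and it is a polynomial in $f/R$ with bounded coefficients. So $g$ is bounded and $|[g^\dagger,g]|\leq CR^{-1}|[f^\dagger,g]|$. Hitchin's equation gives
\begin{equation}\label{eq:bochner}
\partial_z\partial_{\bar z}|g|^2=|\nabla^{\mathrm{Ch}}_zg|^2+|[f^\dagger,g]|^2\geq cR^2|[g^\dagger,g]|^2.
\end{equation}

In a unitary frame $\Pi_i=\left(\begin{smallmatrix}1&b\\0&0\end{smallmatrix}\right)$, so $|\Pi_i|^2=r_i+|b|^2$ and $|[\Pi_i^\dagger,\Pi_i]|\geq|b|$. The maximum principle gives $|b|\leq Ce^{-cR}$ on a smaller disc, with a new $c>0$. Integrating the equality in~\eqref{eq:bochner} against a cut-off function, we get $\|\nabla\Pi_i\|_{L^2}\leq Ce^{-cR}$.

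For $g=(f/R-\ell_i)\Pi_i$, the same integration shows that $[g^\dagger,g]\to0$ in $L^2$. The eigenvalues of $g$ tend to $0$, and a normal nilpotent matrix vanishes. So $g\to0$ in measure, and then uniformly on a smaller disc, since $|g|^2$ is subharmonic.

By Fubini's theorem we can choose a point $y_0$ such that the integrals of $|\nabla\Pi_i|$ along the segment $[y_0,y]$ are at most $e^{-cR/2}$, for all $y$ outside a set of area $o(1)$. Along such a segment, a section of $\im\Pi_i$ that is parallel for $\sum\Pi_j\circ\nabla\circ\Pi_j$ changes its norm by the factor $e^{R(\varphi_i(y)-\varphi_i(y_0))+o(R)}$. On a disc of radius $\rho$ all transports have norm at most $e^{C\rho R}$. So if $\rho$ is small compared to $c$, the transports of the two connections differ by a factor negligibly close to $1$. Take orthonormal bases of the $\im\Pi_i$ at $y_0$, multiply them by $e^{R\varphi_i(y_0)}$, and extend them flatly. By~\eqref{eq:equi}, this frame is adapted on the whole disc. The radius $\rho$ does not depend on the family.

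\emph{Step 3: sectors.} Fix $\vartheta\in\partial_p$. For $w\in\C\setminus\R$, consider the spiral arcs $z=te^{\sqrt{-1}\vartheta+sw}$, $|s|\leq2\sigma$. As $t\to0$ we have $\varphi_i-\varphi_j=t^{\alpha_{ij}}(\chi_{ij}(s)+o(1))$, and this expansion may be differentiated. Choose $w$ generic and then $\sigma$ small, so that $\chi'_{ij}\neq0$ on $[-2\sigma,2\sigma]$ and $\chi_{ij}(\pm\sigma)\neq0$.

For $t\leq t_0$, with $t_0$ small, all differences $\varphi_i-\varphi_j$ are strictly monotone along the arc. By Step~2 and Proposition~\ref{prop:glue}, some frame is adapted on the arc. At an interior point of the arc, its transition matrix to a frame of Step~2 has off-diagonal part of norm less than $1$, so it is also adapted nearby. Let $Y_t$ be the part $|s|\leq\sigma$ of the arc. The minimum of $\varphi_i-\varphi_j$ on $Y_t$ is taken at a fixed end, and is strictly monotone in $t$. Proposition~\ref{prop:glue} now gives a frame adapted on $\bigcup_{t_1\leq t\leq t_0}Y_t$, for every $t_1>0$.

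\emph{Step 4: choice of frames.} Cover $\widehat X$ by finitely many of these discs and sectors. Define the distortion of a flat frame of $x$ on a chart as the supremum of
$$\frac1R\,\bigg|\log\frac{|\sum z_{i\mu}e_{i\mu}(y)|}{\max|z_{i\mu}|e^{R\varphi_i(y)}}\bigg|$$
over $z\neq0$ and $\dist(y,S)\geq1/R$. For each $(x,R)$, choose a frame whose distortion is within $1/R$ of the infimum. Along a family, Steps~2 and~3 and~\eqref{eq:equi} bound the limit of the infimum by $Ct_1^{1/n}$, for every $t_1$. So the distortion of the chosen frames tends to $0$, and they are adapted on the entire charts.
\end{proof}

\begin{prop}\label{prop:Psi}
A family $x$ in $\MB$ is moderate if and only if $R^{-1}\cdot h(x)$ is bounded. For each $a$ there are a neighbourhood $U$, a number $R_0$ and a continuous map
$$\Psi\colon\{(x,R):R>R_0,\ R^{-1}\cdot h(x)\in U\}\to\MB(a)$$
such that, whenever $R^{-1}\cdot h(x)\to a$, the family $\Psi(x,R)$ is mild with residue $\red V_x$.
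\end{prop}

\begin{proof}
Step~1 above gives one implication. Conversely, let $x$ be moderate with $R^{-1}\cdot h(x)$ unbounded. There is a scale $R'$ with $R'/R\to\infty$ such that $R'^{-1}\cdot h(x)$ converges to some $a'\neq0$. At this scale $x$ is mild, so it is represented by mild monodromy matrices. These preserve the standard norm on $K^n$, which is of type $0$. This contradicts Propositions~\ref{prop:limit} and~\ref{prop:unique}.

Embed $\MB(a)$ in $\C^N$. Multiply the entries of the transition matrices of the frames of Proposition~\ref{prop:limit} by the factors $e^{cR}$ that normalize them at fixed points of the overlaps, taken on the boundary when possible. By Proposition~\ref{prop:normal}, the co-ordinates of $\red V_x$ are fixed polynomials in the residues of these entries. The same polynomials in the entries themselves define a map $\Psi_0(x,R)$ to $\C^N$ with the required residues. It need not be continuous.

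Moving $(x,R)$ by at most $e^{-R^2}$ changes neither $\e$ nor the point of $\MB(K)$. By the first assertion and Proposition~\ref{prop:unique}, it changes neither the type nor the reduction. So we may average $\Psi_0$ by a partition of unity subordinate to a cover by sets of this size, without changing its residues. Composing with the nearest point retraction onto $\MB(a)$ gives $\Psi$, by Section~\ref{ssec:limits}.
\end{proof}

For $x\in h^{-1}(a)$ we set $\psi_a(x)=\Psi(R\cdot x,R)$, with $R$ large. Two maps with the property of $\Psi$ are negligibly close. Hence the homotopy class of $\psi_a$ does not depend on any choice.

\section{Asymptotic inversion of the reduction}

\subsection{Approximate local systems}

From each $p\in S$ draw a short segment in every direction that carries an arrow $(\vartheta,i,j)$, so that $\varphi_j<\varphi_i$ along it away from $p$. Let $E$ be the set of outer endpoints.

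Let $\xi\in\cR$ and $R>0$. The sections $e^{R\varphi_i}\ell$, with $\ell$ flat in $L_i$, define a new flat structure on the bundle $\pi_*L$. Cut it along the segments, and reglue it at the point $y$ by
$$1+\sum_{i,j}e^{R(\varphi_j(y)-\varphi_i(y))}N_{\vartheta,i,j}.$$
The result is a local system $V_\xi$ on $\widehat X\setminus E$ which restricts to $W_p$ on $\partial_p$. We frame each of its fibers by transporting the frames of $\xi$, with the connection of $L$, along a fixed path of bounded length in $\widehat X$.

Now let $\xi$ be a mild family. In these frames, the monodromy of $V_\xi$ about a point of $E$ is negligibly close to $1$ near that point. Over $K$, the frames define a norm of type $a$ off $E$, with reduction $\bar\xi$. Proposition~\ref{prop:unique} still applies, since the points of $E$ are removable for $L$ and for bounded subharmonic functions. A chart centred at a point of $E$ is understood to be slit along the segment. By continuity of the $\varphi_i$ we have:
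\begin{itemize}
\item[$(*)$] For each $\kappa>0$, every point of $X$ has a neighbourhood in which the transport of $V_\xi$, along paths of bounded winding about $S\cup E$, has norm at most $e^{\kappa R}$.
\end{itemize}

For each large $R$ fix a geodesic triangulation of $X$ whose edges avoid $S\cup E$. We require that it has at most $R$ simplices and that its mesh tends to $0$ as $R\to\infty$. Consider the Euclidean space of tuples $(A_e)$ of $n\times n$ matrices indexed by the edges. Let $\mathcal Z$ be the set of invertible tuples whose holonomy lies in $\cC_p$ around the triangle containing $p\in D$, and is $1$ around all other triangles. The map $\mathcal Z\to\MB$ is a fiber bundle. Its fibers $\mathcal Z_x$ are the orbits of the group of changes of frames at the vertices.

Let $A=A(\xi,R)$ be the tuple of transport matrices of $V_\xi$. By $(*)$, the $A_e^{\pm1}$ are mild. Here and below, such statements are uniform over the simplices.

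We use the following \emph{straightening}. Let $A'$ be either $A$ or a point of $\mathcal Z$ negligibly close to $A$, and let $V'$ be its local system. Let $s=(s_v)$ be mild matrices at the vertices, with $A'_es_v-s_wA_e$ negligible for all edges $e\colon v\to w$. On each sufficiently small chart, let $s_\alpha\colon V_\xi\to V'$ be the flat extension of one value $s_v$. Then $s_\alpha$ is negligibly close to $s$ at all vertices of the chart. To see this, let all errors be at most $e^{-\kappa R}$, and choose the charts so that $(*)$ holds with $\kappa/10$. Two vertices of a chart are joined, in the homotopy class given by the chart, by a nearby path of $O(R)$ edges and bounded winding. Summing the errors along it gives at most $e^{-\kappa R/2}$.

\begin{prop}\label{prop:close}
Let $\xi$ be a mild family in $\cR$ and $x$ a family in $\MB$. Then $\mathcal Z_x$ is at negligible distance from $A(\xi,R)$ if and only if $R^{-1}\cdot h(x)\to a$ and $\red V_x\cong\bar\xi$.
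\end{prop}

\begin{proof}
Let $A'\in\mathcal Z_x$ be negligibly close to $A$, and straighten $s=1$. We obtain flat isomorphisms $s_\alpha$ from $V_\xi$ to the local system of $x$, with $s_\alpha^{-1}s_\beta-1$ negligible. They show that $x$ is moderate, and they transport the norm of $V_\xi$ to a norm of type $a$ with reduction $\bar\xi$. Propositions~\ref{prop:Psi} and~\ref{prop:unique} give the conclusion.

Conversely, lift an isomorphism $\bar\xi\cong\red V_x$ to flat isometries $s_\alpha$ on charts. After shrinking the cover, $s_\alpha^{-1}s_\beta-1$ is uniformly negligible. At each vertex, use one $s_\alpha$ to frame the local system of $x$. Each edge is a union of boundedly many arcs contained in charts, so the resulting point of $\mathcal Z_x$ is negligibly close to $A$.
\end{proof}

\subsection{Correction to flat connections}

\begin{prop}\label{prop:newton}
Let $\xi$ be mild and $A=A(\xi,R)$.
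\begin{enumerate}
\item If $s$ is mild and $d_As=(A_es_v-s_wA_e)_e$ is negligible, then $s$ is negligibly close to a constant scalar.
\item The distance from $A$ to $\mathcal Z$ is negligible. Every tuple negligibly close to $A$ has a unique nearest point in $\mathcal Z$.
\item If $\mathcal Z_x$ is at negligible distance from $A$, it has a unique point nearest to $A$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $s$ is not negligible, its straightening satisfies the hypotheses of Proposition~\ref{prop:unique}. It thus induces an automorphism of $\bar\xi$, which is a scalar $\bar z$. The same argument shows that $s-z$ is negligible, since it induces $0$.

(2) We write equations for $\mathcal Z$ near $A$. At the triangle containing $p\in D$, let $\Pi_\mu$ be the spectral projectors of the holonomy of $A$, and let $q$ be the minimal polynomial of $\cC_p$. A nearby holonomy $y$ lies in $\cC_p$ if and only if $\sum\Pi_\mu q(y)\Pi_\mu=0$. At the other triangles the equation is $y-1=0$. We omit the trace of one of the latter, which is redundant because $\prod\det y=1$. This gives a holomorphic map $F$ on a ball about $A$ whose radius has mild inverse. Its first two derivatives are mild, and $F(A)$ is negligible.

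We claim that $dF_A$ has a mild right inverse. Otherwise there is a covector $\sum_\Delta\tr(s_\Delta\dot y_\Delta y_\Delta^{-1})$ of norm $1$ with negligible pull-back. Here $\Delta$ runs over the triangles, $s_\Delta$ commutes with the holonomy $y_\Delta$ up to a negligible error, and one $s_\Delta$ is trace-free. The component of the pull-back on an edge is the difference of the $s_\Delta$ of the two adjacent triangles, transported to that edge. Transporting the $s_\Delta$ to the vertices, we therefore get a section as in (1). It is negligibly close to a scalar, and this scalar is negligible by the trace condition. This contradicts the normalization and proves the claim.

Newton's method now gives a zero of $F$ negligibly close to $A$. The right inverse persists near $A$. So, for $A',A''\in\mathcal Z$ negligibly close to $A$, Taylor's formula gives
\begin{equation}\label{eq:reach}
\dist(A''-A',T_{A'}\mathcal Z)\leq M|A''-A'|^2
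\end{equation}
with $M$ mild. If both are nearest to a tuple $B$, at negligible distance $\rho$, then $B-A'$ is normal to $\mathcal Z$ and
$$|A''-A'|^2=2\Re\langle B-A',A''-A'\rangle\leq2\rho M|A''-A'|^2.$$
Hence $A'=A''$.

(3) It suffices to prove~\eqref{eq:reach} for $\mathcal Z_x$. Let $A''$ be obtained from $A'$ by a change of frames $g$ of norm $1$. By (1) we can rescale it to $g=1+s$, with $s$ negligible and trace-free at one vertex. Applying (1) to $s/|s|$ shows that $|s|$ is at most a mild multiple of $|d_{A'}s|$, hence of $|A''-A'|$. Finally, $A''-A'$ differs from the tangent vector $-d_{A'}s$ by at most a mild multiple of $|s|^2$.
\end{proof}

\begin{prop}\label{prop:equiv}
The map $\psi_a$ is a homotopy equivalence.
\end{prop}

\begin{proof}
For $\eta\in\MB(a)$, let $\xi\in\cR$ be a representative of minimal norm. Let $\Phi(\eta)\in\MB$ be the class of the point of $\mathcal Z$ nearest to $A(\xi,R)$. Another choice of $\xi$ changes $A$ by unitary changes of frames, so it does not affect $\Phi$.

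Fix a ball $U$ about $a$, as in Proposition~\ref{prop:Psi}, such that $h^{-1}(a)\subset h^{-1}(U)$ is a homotopy equivalence. For a mild family $\eta$, Propositions~\ref{prop:newton} and~\ref{prop:close} show that $\Phi(\eta)$ is defined, that it lies in $h^{-1}(R\cdot U)$, and that $\Psi(\Phi(\eta),R)$ is negligibly close to $\eta$. By Section~\ref{ssec:limits} there is therefore $\delta>0$ such that, for all large $R$, we have maps
$$h^{-1}(R\cdot a)\xrightarrow{\ \Psi\ }\{\eta\in\MB(a):|\eta|\leq e^{\delta R}\}\xrightarrow{\ \Phi\ }h^{-1}(R\cdot U)\xrightarrow{\ \Psi\ }\MB(a),$$
and the segment from $\eta$ to $\Psi\Phi(\eta)$ retracts onto $\MB(a)$. The map $\Phi$ is continuous because nearest points are unique. Thus $\Psi\Phi$ is homotopic to the inclusion.

For $x\in h^{-1}(R\cdot a)$, let $\xi$ be a minimal representative of $\Psi(x,R)$. By Propositions~\ref{prop:close} and~\ref{prop:newton}, $\mathcal Z_x$ has a unique point $A'$ nearest to $A(\xi,R)$, at negligible distance. Project the segment from $A$ to $A'$ to $\mathcal Z$, and then to $\MB$. This is a path from $\Phi\Psi(x)$ to $x$ which depends continuously on $x$. For large $R$ it stays in $h^{-1}(R\cdot U)$, by Proposition~\ref{prop:close}. So $\Phi\Psi$ is also homotopic to the inclusion.

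For large $R$ both inclusions are homotopy equivalences. It follows that all three maps, and their composite, are homotopy equivalences. The argument also shows that $h^{-1}(a)$ is empty if and only if $\MB(a)$ is.
\end{proof}

\section{Proof of Theorems~\ref{thm:fiber} and~\ref{thm:open}}

\subsection{Weights over subsets of the Hitchin base}

For a compact semialgebraic set $Q\subset\B$, let $\mathfrak h_Q$ be the filter on $\MB^+$ generated by the sets
$$\{(x,t):R>R_0,\ R^{-1}\cdot h(x)\in U\},$$
where $U$ is an open neighbourhood of $Q$. It is moderate by Proposition~\ref{prop:Psi}. Rescaling the Higgs field and using that $h$ is proper, we get
$$H^*(\mathfrak h_Q)=H^*(h^{-1}(Q))\otimes H^*(\C^\times).$$

The filter $\mathfrak h_Q$ is equal to its hull. Indeed, let $\omega\supset\widehat{\mathfrak h}_Q$ be an ultrafilter, and take $\omega'\supset\mathfrak h_Q$ as in Proposition~\ref{prop:hull}. By Propositions~\ref{prop:Psi} and~\ref{prop:limit}, both give normed local systems, which become isomorphic over a common field. Their types agree by Proposition~\ref{prop:unique}. So $\lim_\omega R^{-1}\cdot h(x)\in Q$, that is, $\omega\supset\mathfrak h_Q$. This is a version of~\cite[Theorem~B(1)]{HS}.

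For compact semialgebraic pairs put $\HH^*(Q,Q')=H^*(h^{-1}(Q),h^{-1}(Q'))$. This is the cokernel of cup product with the class of $dt/t$ on $H^*(\mathfrak h_Q,\mathfrak h_{Q'})$. By Section~\ref{ssec:mhs} it thus carries a mixed Hodge structure. Restrictions, cup products, connecting homomorphisms and the map $H^*(\MB)\to\HH^*(Q)$ respect these structures.

\begin{prop}\label{prop:mhs}
The map $\psi_a^*\colon H^*(\MB(a))\to\HH^*(\{a\})$ is an isomorphism of mixed Hodge structures.
\end{prop}

\begin{proof}
Let $\Theta_R\in T$ take the value $\exp(-2R\Re\int_\gamma\lambda)$ on $\gamma$. Let $\mathfrak g$ be the image of $\mathfrak h_a$ under the continuous map
$$(x,t)\mapsto(x,\Theta_R\Psi(x,R),t)\in(\MB\times\MB(a))^+.$$
The two projections give morphisms of mixed Hodge structures
$$H^*(\mathfrak h_a)\xrightarrow{\ \mathrm{pr}_1^*\ }H^*(\widehat{\mathfrak g})\xleftarrow{\ \mathrm{pr}_2^*\ }H^*(\MB(a)).$$
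The first is injective, because $\mathrm{pr}_1$ has the section just displayed.

Along an ultrafilter containing $\mathfrak g$, the second component $\eta$ lies in the set~\eqref{eq:class} for $V_x$. This set does not depend on $\e$. By Propositions~\ref{prop:hull} and~\ref{prop:unique}, the same therefore holds for every ultrafilter containing $\widehat{\mathfrak g}$. So $\Theta_R^{-1}\eta$ is mild and negligibly close to $\Psi(x,R)$, and these two maps are homotopic on a member of $\widehat{\mathfrak g}$. Since $\Theta_R$ is homotopic to the identity, $\mathrm{pr}_2^*=\mathrm{pr}_1^*\Psi^*$. By strictness of $\mathrm{pr}_1^*$, the map $\Psi^*$ is a morphism of mixed Hodge structures. Hence so is $\psi_a^*$, which is bijective by Proposition~\ref{prop:equiv}.
\end{proof}

\subsection{Comparison of the filtrations}

By Propositions~\ref{prop:severi},~\ref{prop:variety} and~\ref{prop:equiv}, the image of $h$ has dimension at most $d$. Stratify it algebraically so that $\mathbf Rh_*\Q$ and its perverse truncations are constructible, and so that $g(a)$ is at least the dimension of the stratum through $a$.

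Let $U$ be semialgebraic and open, and choose a proper continuous semialgebraic function $\rho\colon U\cap h(\MD)\to[0,\infty)$. Put $Q=\{\rho\leq c\}$ and $\partial Q=\{\rho=c\}$, with $c$ large. By Hardt's triviality theorem~\cite[Section~9.3]{BCR}, the above complexes have the same cohomology on $U$, on $Q$ and on $Q\setminus\partial Q$. We give $H^*(h^{-1}(U))$ the mixed Hodge structure of $\HH^*(Q)$. It does not depend on the choices, and it has the compatibilities stated in Theorem~\ref{thm:open}.

We will describe both filtrations as kernels of restriction to certain subcomplexes. These are variants of the basic sets of M.~Goresky and R.~MacPherson~\cite{GM}, and they replace the generic flags of~\cite{dCM}.

Triangulate $(Q,\partial Q)$ compatibly with the strata and pass to the barycentric subdivision. Label the barycentre of a simplex $\tau$ by $2d-\dim\tau$. For a simplex $\sigma$ of the subdivision, with labels $e_0<\dots<e_m$, put
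$$\nu(\sigma)=m+\lfloor e_0/2\rfloor.$$
The interior of $\sigma$ lies in a stratum of complex dimension at least $d-\lfloor e_0/2\rfloor$. For $a$ in this interior, excision, connecting homomorphisms and Proposition~\ref{prop:mhs} give an isomorphism of mixed Hodge structures
\begin{equation}\label{eq:cell}
\HH^j(\sigma,\partial\sigma)\cong H^{j-m}(\MB(a)).
\end{equation}
By~\eqref{eq:level}, its weights are at least $2(j-\nu(\sigma))$. By the support condition, the stalk at $a$ of $\ptau_{\leq k+d}\mathbf Rh_*\Q$ lies in degrees at most $k+\lfloor e_0/2\rfloor$. Filtering by skeleta, we conclude that a pair of subcomplexes $(Y,Y')$ with $\nu\leq s$ on $Y$ satisfies
\begin{equation}\label{eq:vanish}
W_{2(j-s)-1}\HH^j(Y,Y')=0,\qquad H^j\big(Y,Y';\ptau_{\leq j-s-1+d}\mathbf Rh_*\Q\big)=0.
\end{equation}

Poincar\'e duality on $h^{-1}(Q\setminus\partial Q)$ gives a perfect pairing between $\HH^j(Q)$ and $\HH^{4d-j}(Q,\partial Q)$. It factors through $\HH^{4d}(Q,\partial Q)$. Since $\MB(a)$ is affine, only simplices of dimension $2d$ contribute to this group in~\eqref{eq:cell}, and for them $g(a)=d$. So it is pure of weight $4d$. This, and Verdier self-duality of $\mathbf Rh_*\Q[2d]$, give
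\begin{equation}\label{eq:dual}
(W_{4d-2k-1})^\perp=W_{2k},\qquad(P_{2d-k-1})^\perp=P_k,
\end{equation}
where $P$ on the relative group is defined by the same truncations.

Fix $j,k$ and put $s=j-k-1$. We may assume $-1\leq s\leq2d$: the argument below shows that the filtration steps are everything for $s=-1$ and zero for $s=2d$. List the labels in the order
$$0,2,4,\dots,2d,\ 2d-1,\dots,3,1.$$
Let $Y$ be the full subcomplex on the first $s+1$ labels, and $Y^*$ the one on the remaining $2d-s$. If $e$ belongs to the first group, so do all even labels less than $e$. If it belongs to the second, so do all odd labels less than $e$. In either case, at least $\lfloor e/2\rfloor$ labels of its group are less than $e$. Hence
$$\nu\leq s\ \text{ on }Y,\qquad\nu\leq2d-s-1\ \text{ on }Y^*.$$
Define
\begin{align*}
N&=\ker\big(\HH^j(Q)\to\HH^j(Y)\big),\\
N^*&=\ker\big(\HH^{4d-j}(Q,\partial Q)\to\HH^{4d-j}(Y^*,Y^*\cap\partial Q)\big).
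\end{align*}
By~\eqref{eq:vanish}, $N$ contains $W_{2k+1}$ and $P_k$, while $N^*$ contains $W_{4d-2k-1}$ and $P_{2d-k-1}$.

The spaces $N$ and $N^*$ are orthogonal. Indeed, consider the simplicial map $Q\to[0,1]$ which sends $Y$ to $0$ and $Y^*$ to $1$. It is a stratified product over $(0,1)$. So a class in $N$ vanishes over $[0,\frac12]$, a class in $N^*$ vanishes over $[\frac12,1]$ relative to $\partial Q$, and their cup product is zero. Now~\eqref{eq:dual} gives
$$W_{2k+1}\subset N\subset W_{2k},\qquad P_k\subset N\subset P_k.$$
Thus $P_k=N=W_{2k}=W_{2k+1}$, which proves Theorem~\ref{thm:open}.

Finally, let $U$ be a small ball about $a$. Restriction $H^*(h^{-1}(U))\to H^*(h^{-1}(a))$ is then an isomorphism of mixed Hodge structures, and it identifies the perverse filtrations by constructibility. Theorem~\ref{thm:fiber} follows from Theorem~\ref{thm:open} and Propositions~\ref{prop:equiv} and~\ref{prop:mhs}. \qed

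\end{document}
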